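\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\SWcal}{\mathcal{SW}}
\newcommand{\SWbb}{\mathbb{SW}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\del}{\partial}

\title[Moduli spaces of 4-manifolds with infinite Betti numbers]{The moduli space of a 4-manifold may have infinite Betti numbers in all degrees above one}
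\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $X=2\CP^2\#10\overline{\CP}^2$, we prove that $H_k(B\Diff(X);\Z)$ is infinitely generated for every $k\geq1$ and has infinite rank for every $k\geq2$. In degrees $k\ge2$ we find $\Z^\infty$-summands of classes that are topologically trivial and die after one stabilization by $S^2\times S^2$. In even degrees such summands exist for every $E(n)\#S^2\times S^2$. We also show that rational homological stability fails for every simply-connected closed $4$-manifold in every even degree $k\geq4$. The classes are detected by cup products of one-parameter Seiberg--Witten invariants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
This paper concerns the size of the homology of the moduli space $B\Diff(X)$ of a simply-connected closed smooth manifold $X$. In even dimensions $\geq6$, this homology is finitely generated in each degree \cite{BKK}. Konno \cite{Ko} showed that dimension $4$ is different. Let $E(n)$ be the simply-connected elliptic surface with Euler characteristic $12n$ and no multiple fibers. He proved that, for $n\geq2$ and $k\geq1$, the group $H_k(B\Diff(E(n)\#kS^2\times S^2);\Z)$ contains $(\Z/2)^\infty$.

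In that theorem the manifold changes with the degree, and all the classes are $2$-torsion. We show that one manifold serves for all degrees, and that above degree one the infiniteness is already rational.

\begin{thm}\label{thm:main}
Let $X=2\CP^2\#10\overline{\CP}^2$. Then $H_k(B\Diff(X);\Z)$ is infinitely generated for every $k\geq1$, and
\[
\dim H_k(B\Diff(X);\Q)=\infty\quad\text{for every }k\geq2.
\]
The same holds for the homology of the mapping class group $\pi_0(\Diff(X))$.
\end{thm}

As far as we know, no simply-connected closed manifold was previously known whose moduli space has an infinite Betti number.

The manifold above is $E(1)\#S^2\times S^2$, and for $k\geq2$ Theorem~\ref{thm:main} comes from a more precise statement. Let $\mathring X$ be the complement of an open ball in $X$. Write $i:\Diff(X)\to\Homeo(X)$ for the inclusion, and $s:\Diff_\del(\mathring X)\to\Diff_\del(\mathring X\#S^2\times S^2)$ for extension by the identity. Put $\Z^\infty=\bigoplus_{\mathbb N}\Z$.

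\begin{thm}\label{thm:kernel}
Let $n\geq1$ and $k\geq2$, and suppose that $n=1$ or that $k$ is even. Set $X=E(n)\#S^2\times S^2$. Then the kernel of each of the maps
\begin{align*}
i_*&:H_k(B\Diff(X);\Z)\to H_k(B\Homeo(X);\Z),\\
s_*&:H_k(B\Diff_\del(\mathring X);\Z)\to H_k(B\Diff_\del(\mathring X\#S^2\times S^2);\Z)
\end{align*}
has a direct summand isomorphic to $\Z^\infty$.
\end{thm}

Konno and Lin \cite{KL} disproved homological stability in dimension $4$ by means of $2$-torsion classes. Auckly and Ruberman \cite[\S1]{AR} raised the problem of doing so with rational coefficients. Our construction solves it.

\begin{thm}\label{thm:instability}
Let $X$ be any simply-connected closed smooth $4$-manifold, and let $k\geq4$ be even. Then $H_k(B\Diff_\del(\mathring X\#NS^2\times S^2);\Q)$ is infinite-dimensional for infinitely many $N$. Moreover, the stabilization map on this group fails to be injective for infinitely many $N$.
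\end{thm}

We do not obtain infinite rank in degree one; see Section~\ref{sec:questions}.

\subsection{Related results}

\begin{rmk}[Degree one]
Infinitely generated mapping class groups of simply-connected $4$-manifolds were found independently by Baraglia \cite{Ba} and Konno \cite{Ko}, building on Ruberman's work \cite{Ru}. Baraglia and Tomlin \cite{BT} proved that the mapping class group of $2\CP^2\#10\overline{\CP}^2$ is infinitely generated, so the case $k=1$ of Theorem~\ref{thm:main} should be credited to them. For examples with odd $b^+$, see \cite{Ba2}.
\end{rmk}

\begin{rmk}[Infinite rank for subgroups]
Baraglia \cite{Ba} mapped an index two subgroup of certain mapping class groups onto $\Z^\infty$. Auckly and Ruberman \cite{AR} found $\Z^\infty$-summands in the homology of classifying spaces of Torelli diffeomorphism groups, in a finite range of degrees for each manifold. Neither result gives rational classes for the full group, which contains elements reversing the orientations of the Seiberg--Witten moduli spaces.
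\end{rmk}

\subsection{Scheme of the proof}
Baraglia \cite{Ba} assembled the one-parameter Seiberg--Witten invariants into a twisted class $\phi$ of degree one. We use its cup powers. Even powers yield untwisted classes. So do the odd powers $\phi^k$, $k\geq3$, when $b^+=2$, because two spin$^c$ structures can then determine the homology orientation.

To evaluate $\phi^k$ for all $k$, one would like arbitrarily many commuting diffeomorphisms of a fixed manifold with independent invariants. We first work on manifolds $M$ with $\pi_1=\Z$ that contain $m$ parallel non-separating $3$-tori. Near each $3$-torus we perform a knot surgery, and we move the surgery region around that $3$-torus. This gives a family over $T^m$. Surgery on a circle generating $\pi_1(M)$ yields a manifold $X$ that does not depend on $m$.

The family does not preserve the circle, so we pass to a space $P\to T^m$ of choices of circle. By embedding calculus, the Betti numbers of the fiber of $P$ are bounded independently of $m$. A dimension count then shows that most of $H_k(T^m;\Q)$ lifts to $P$ when $m$ is large. One further knot surgery, away from all the motion, turns a single lifted class into infinitely many independent ones.

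Twists along $3$-tori in knot-surgered manifolds appear in Gompf's work on corks \cite{Go17}. The idea that spaces of circles are insensitive to smooth structures is from \cite{AS,KK}. The passage from $M$ to $X$ uses a surgery formula of Qiu \cite{Qiu}.

\subsection{Structure of the paper}
Section~\ref{sec:construction} constructs the homology classes, and Section~\ref{sec:classes} the characteristic classes. Section~\ref{sec:computing} pairs them and proves Theorem~\ref{thm:kernel}. Section~\ref{sec:addenda} completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:instability}. All manifolds are smooth and oriented, and we identify $H_2$ with $H^2$ on closed $4$-manifolds.

\section{Construction of homology classes}\label{sec:construction}

\subsection{Knot surgery in a cusp neighborhood}
A \emph{cusp neighborhood} $C$ is obtained from $T^2\times D^2$ by attaching two $2$-handles. The attaching circles lie in distinct boundary fibers, form a basis of $H_1(T^2)$, and have framing $-1$ relative to the fibers. A \emph{section disk} is a disk $\{\mathrm{pt}\}\times D^2$ missing the handles.

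For a knot $K$, the knot surgery $C_K$ \cite{FS} replaces a neighborhood of an interior fiber by $S^1\times(S^3\setminus\nu K)$. The longitude is glued to $\del D^2$, and the factor $S^1$ and the meridian are glued to the two basis circles. Thus $C_K$ is simply connected. A degree one map from the knot exterior to a solid torus induces a \emph{collapse map} $C_K\to C$. It is an isomorphism on homology and is the identity outside the surgery region.

We use the following theorem of Tange \cite{Tan} (see also \cite{Ak}): for every knot $K$,
\begin{equation}\label{eq:Tange}
C_K\cup_\del(-C)\cong S^2\times S^2 .
\end{equation}
Its consequences below are known; compare \cite{Bay} for (ii).

\begin{lem}\label{lem:cusp}
Let $K$ be a knot.
\begin{enumerate}
\item[(i)] Suppose that $C$ lies in a $4$-manifold, and that an embedded sphere $S$ of square zero meets $C$ in a section disk. Then a regular neighborhood of $C\cup S$ is a punctured $S^2\times S^2$. Its diffeomorphism type rel boundary is unchanged when $C$ is replaced by $C_K$.
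\item[(ii)] $C_K\#S^2\times S^2$ is diffeomorphic to $C\#S^2\times S^2$ rel boundary.
\item[(iii)] $C_K$ is homeomorphic to $C$ rel boundary.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The manifold $C$ has a handle decomposition with one $0$-handle and one $2$-handle, whose cocore is a section disk. So the neighborhood is the punctured double of $C$. Apply \eqref{eq:Tange} and Cerf's theorem $\Gamma_4=0$.

(ii) Attach a collar to $C$, and extend a section disk into the collar. Surger its boundary circle $\mu$, using the framing that extends over the disk. The result is $C\#S^2\times S^2$, and the disk closes up to a sphere as in (i). Hence the same surgery on $\mu\subset C_K$ also gives $C\#S^2\times S^2$. On the other hand, $\mu$ is null-homotopic in $C_K$, so the surgery adds an $S^2$-bundle over $S^2$ as a connected summand. This bundle is trivial because the result is spin.

(iii) The collapse map gives an isometry of intersection forms compatible with the identity of the boundary. The forms are even, and $C_K\cup(-C)$ is spin. By Boyer's theorem \cite[0.7, 0.8]{Bo}, these conditions imply that the identity of the boundary extends to a homeomorphism.
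\end{proof}

\subsection{A manifold with infinite cyclic fundamental group}
Give $E(n)$ its Lefschetz fibration with $12n$ vanishing cycles alternating between two curves $a,b$ that meet once. We work with a manifold $Z$ as follows; the main example is $Z=E(n)$.

\begin{assum}\label{assum}
$Z$ is a closed symplectic $4$-manifold with $2\chi(Z)+3\sigma(Z)\geq0$. It agrees with some $E(n)$ outside a neighborhood of one regular fiber. Another regular fiber $F$ is symplectic in $Z$, and $Z\setminus F$ is simply connected.
\end{assum}

Let $\bT=\R^3/\Z^3$, with coordinates $(x,y,z)$. Let
\[
V=\bT\times[0,1]\,/\,(x,y,z,1)\sim(x,y,z+y,0)
\]
be the Kodaira--Thurston manifold, and call the last coordinate $u$. It has the symplectic form $dx\wedge dy+(dz+u\,dy)\wedge du$, with trivial canonical class. Consider three tori and a circle in $V$:
\[
T=\{z=\tfrac12,\,u=\tfrac34\},\quad T'=\{x=\tfrac12,\,u=\tfrac14\},\quad \Theta=\{y=z=0\},\quad \gamma=\{x=y=z=0\}.
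\]
Let $M_0$ be the symplectic fiber sum of $V$ and $Z$ along $T$ and $F$, with the $y$- and $x$-circles matched to $a$ and $b$. The $x$- and $y$-circles normally generate $\pi_1(\bT)$ in $\pi_1(V)$. So $\pi_1(M_0)=\Z$, generated by $\gamma$. Also $M_0$ has the Euler characteristic and signature of $Z$, and $b^+(M_0)=b^+(Z)+1$.

We write $T,T'\in H_2(M_0)$ also for the classes of parallel copies in $\bT=\bT\times\{0\}$. The $xz$-torus is null-homologous, because the monodromy changes the $xy$-torus by it. We have $\Theta\cdot T'=\pm1$ and $\Theta\cdot T=0$. Moreover $T$ has a dual class, obtained by joining the torus $\{x=y=0\}$ to a surface dual to $F$. Therefore the image of $H_2(\bT)$ is the primitive isotropic lattice
\[
\Lambda=\Z T\oplus\Z T'\subset H_2(M_0).
\]

We next attach three disjoint $2$-handles to the slab $\bT\times[0,\frac12]$ inside $M_0$. Consider the following circles on its boundary, where $\epsilon$ is small:
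\[
\{x=z=\tfrac12,\ u=\tfrac12\},\qquad \{x=\tfrac12,\ z=y+\tfrac12,\ u=0\},\qquad \{y=\tfrac12,\ z=\tfrac12+\epsilon,\ u=\tfrac12\}.
\]
Move them in the $u$-direction, away from the slab, until they reach $\del\nu T$. There they become $a$, $a$ and $b$, in distinct fibers. Cap them off by disjoint vanishing disks in $Z$. Thickening the resulting disks gives handles $h_1,h_2,h_3$, which miss $\Theta$. Their framings are $-1$ relative to the translation-invariant ones. In particular,
\[
C'=\{\tfrac14\leq x\leq\tfrac34,\ 0\leq u\leq\tfrac12\}\cup h_1\cup h_2
\]
is a cusp neighborhood with fiber $T'$. Two further adjacent singular fibers give a cusp neighborhood $C\subset Z\setminus\nu F$ that misses the handles. Its fiber is homologous to $T$.

Write $V=S^1_x\times Y$, where $Y$ is the mapping torus of $(y,z)\mapsto(y,z+y)$. Isotope this map, fixing the origin, to a Dehn twist that is the identity near the origin. This frames $\gamma$ in $Y$, and together with $\del_x$ it frames $\gamma$ in $M_0$. Let $X$ be the result of surgery on $\gamma\subset M_0$. Since $\gamma$ generates $H_1$, the complement of $\gamma$ identifies the intersection lattices of $M_0$ and $X$.

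\begin{lem}\label{lem:X}
We have $X\cong Z\#S^2\times S^2$. The diffeomorphism type of $X$ is unchanged by arbitrary simultaneous knot surgeries in $C$ and $C'$.
\end{lem}

\begin{proof}
Surgery on $\gamma\subset Y$ gives the open book whose page is a punctured torus and whose monodromy is a Dehn twist along the $z$-circle. This is a Hopf stabilization of the open book with identity monodromy on an annulus around the $y$-circle. So the surgered manifold is $S^1\times S^2$, with the $y$-circle as $S^1\times\{\mathrm{pt}\}$. Multiplying by $S^1_x$, we get a surgery along $\Theta$ that turns $(V,T)$ into $(T^2\times S^2,T^2\times\{\mathrm{pt}\})$. It therefore turns $M_0$ into $Z$.

The trace of this operation is $S^1$ times a $4$-dimensional $2$-handle. This decomposes as a $5$-dimensional $2$-handle along $\gamma$, followed by a $3$-handle. The middle level is $X$. Seen from the other end, it is a surgery on a circle in $Z$, hence the connected sum of $Z$ with an $S^2$-bundle over $S^2$. If $Z$ is not spin, the two bundles give the same manifold. If $Z$ is spin, so is $M_0$, because $V$ is spin and $H^1(V;\Z/2)\to H^1(T;\Z/2)$ is onto. Then $X$ has an even form, and the bundle is trivial.

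The surgery on $\gamma$ compresses $\Theta$ to a sphere $S\subset X$ of square zero. It meets $C'$ in a section disk and misses $C$. By Lemma~\ref{lem:cusp}(i), knot surgery in $C'$ has no effect, and $X$ has an $S^2\times S^2$ summand disjoint from $C$. By Lemma~\ref{lem:cusp}(ii), knot surgery in $C$ has no effect either.
\end{proof}

\subsection{Families over the torus}
For a knot $J$, let $M_J$ be obtained from $M_0$ by replacing $C$ with $C_J$.

Fix $m\geq1$. For $1\leq j\leq m$, let $K_j$ be a twist knot with Alexander polynomial
\[
\Delta_j(t)=1+j(t-2+t^{-1}).
\]
Divide $[0,\frac12]$ into intervals $I_1,\dots,I_m$ with midpoints $u_j$. Let $W_j$ be the knot surgery of $\bT\times I_j$ along $\{x=0,\,u=u_j\}$ using $K_j$, with the same gluing convention as in $C'$.

For $\theta\in T^m=(\R/\Z)^m$, define $M_{J,\theta}$ by removing each $\bT\times I_j$ from $M_J$ and inserting $W_j$, translated by $\theta_j$ in the $x$-direction. These manifolds form a smooth bundle over $T^m$. The collapse maps give a fiberwise homology equivalence $q$ from this bundle to $T^m\times M_J$. In particular, the monodromy acts trivially on homology.

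At $\theta^0=(\frac12,\dots,\frac12)$, the manifold $M_{J,\theta^0}$ is the knot surgery of $M_J$ in $C'$ using $K_1\#\cdots\#K_m$. It contains $\gamma$, and surgery on $\gamma$ gives $X$ by Lemma~\ref{lem:X}. But $\gamma$ runs into the $j$-th surgery region when $\theta_j=0$, so we must allow $\gamma$ to move. Set
\[
U_\theta=W_1\cup\dots\cup W_m\cup h_1\cup h_2\cup h_3\subset M_{J,\theta}.
\]
This manifold does not depend on $J$, and its Betti numbers do not depend on $m$. It is simply connected. Indeed, $h_1$ and $h_2$ kill the $y$- and $z$-circles, and hence the fundamental groups of all the pieces $S^1\times(S^3\setminus\nu K_j)$. What remains is generated by the $x$-circle, which $h_3$ kills.

Let $\mathcal F_\theta$ be the space of neat embeddings $[0,\frac12]\times D^3\to U_\theta$ that agree near both ends with the framed neighborhood of $\gamma$. These spaces form a fiber bundle over $T^m$. Let $P$ be the path component of its total space that contains the original embedding over $\theta^0$.

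A point of $P$ determines a framed circle in $M_{J,\theta}$, equal to $\gamma$ outside $U_\theta$. Fiberwise surgery gives a smooth bundle
\[
X\to E_J\to P .
\]
It is the union of a bundle that is independent of $J$ and a trivial bundle whose fiber contains $C_J$.

\subsection{Lifting homology classes}

\begin{lem}\label{lem:bounded}
There are constants $\nu_p$, independent of $m$, such that $\dim H_p(\mathcal F_\theta;\Q)\leq\nu_p$.
\end{lem}

\begin{proof}
Call a collection of spaces \emph{bounded} if, for each $p\geq1$, their groups $\pi_p$ at all base points are polycyclic of uniformly bounded Hirsch length. By the homotopy exact sequence, this property passes to loop spaces and homotopy fibers. It also passes from base and fiber to the total space of a fibration. For simply-connected spaces of finite type, it is equivalent to a uniform bound on each Betti number, by induction over the Postnikov tower.

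As $m$ varies, the manifolds $U=U_\theta$ thus form a bounded collection. So do the complements of $r$ points in $U$, for each fixed $r$. By the Fadell--Neuwirth fibrations, so do the configuration spaces of $r$ ordered points in $U$.

Embedding calculus approximates the space $\mathrm{Emb}$ of arcs in $U$ with fixed ends by a tower of spaces $\mathcal T_r$ with the following properties \cite{We,GW,GK}.
\begin{itemize}
\item $\mathcal T_1$ is homotopy equivalent to the loop space of the unit tangent bundle of $U$.
\item A non-empty homotopy fiber of $\mathcal T_r\to\mathcal T_{r-1}$ is an $r$-fold loop space of the total homotopy fiber of an $r$-cube of configuration spaces of at most $r$ points in $U$.
\item Since the codimension is $3$, the connectivity of $\mathrm{Emb}\to\mathcal T_r$ tends to infinity with $r$, uniformly in $U$.
\end{itemize}
So the spaces $\mathrm{Emb}$ form a bounded collection. They are connected, by general position. Up to homotopy, $\mathcal F_\theta$ fibers over $\mathrm{Emb}$ with fiber $\Omega SO(3)$. Hence the spaces $\mathcal F_\theta$ form a bounded collection, and each has at most two components.

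The universal covers of these components therefore have uniformly bounded Betti numbers. If $\pi$ is polycyclic of Hirsch length $h$ and $R$ is a finite-dimensional rational representation, then $\dim H_*(\pi;R)\leq2^h\dim R$, by induction along a subnormal series with cyclic quotients. The spectral sequence of the universal cover now gives the bound.
\end{proof}

\begin{pro}\label{pro:lift}
For fixed $k\geq2$, the cokernel of $H_k(P;\Q)\to H_k(T^m;\Q)$ has dimension $O(m^{k-2})$. In particular, this map is non-zero for large $m$.
\end{pro}

\begin{proof}
The fiber of $P\to T^m$ is a non-empty union of components of $\mathcal F_\theta$. So in the rational Serre spectral sequence, $E^2_{k,0}$ surjects onto $H_k(T^m;\Q)$, and $\dim E^2_{l,p}\leq\binom ml\nu_p$. The differentials leaving $E_{k,0}$ land in subquotients of $E^2_{k-p-1,p}$ for $1\leq p\leq k-1$. The cokernel thus has dimension at most $\sum_{p=1}^{k-1}\binom m{k-p-1}\nu_p$, while $\dim H_k(T^m;\Q)=\binom mk$.
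\end{proof}

Fix a ball in $C$ away from the knot surgery region. Then $E_J$ has a classifying map $P\to B\Diff_\del(\mathring X)$. For $\beta\in H_k(P;\Z)$, set
\[
\mathring\alpha_J=(E_J)_*\beta-(E_O)_*\beta\in H_k(B\Diff_\del(\mathring X);\Z),
\]
where $O$ is the unknot. Let $\alpha_J$ be the image of $\mathring\alpha_J$ in $H_k(B\Diff^+(X);\Z)$.

\begin{lem}\label{lem:trivial}
We have $i_*\alpha_J=0$ and $s_*\mathring\alpha_J=0$.
\end{lem}

\begin{proof}
The bundle $E_J$ is obtained from $E_O$ by replacing $P\times C$ with $P\times C_J$. By Lemma~\ref{lem:cusp}(iii), the two bundles are topologically isomorphic. By Lemma~\ref{lem:cusp}(ii), they become smoothly isomorphic after one stabilization. The disk theorem allows us to make this isomorphism respect the chosen ball.
\end{proof}

\section{Characteristic classes from Seiberg--Witten theory}\label{sec:classes}

\subsection{Construction of the characteristic classes}
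Let $X$ be simply connected and closed, with $b^+(X)\geq2$ and $2\chi(X)+3\sigma(X)\geq4$. This holds for $X=Z\#S^2\times S^2$. Let $\calS$ be the set of non-zero characteristic classes $c\in H^2(X;\Z)$ with
\[
c^2=2\chi(X)+3\sigma(X)-4 .
\]
We regard them as spin$^c$ structures, and they have formal dimension $-1$. For an isometry $f$ of $H^2(X;\Z)$, let $\sgn(f)=\pm1$ record its action on the orientation of maximal positive subspaces.

We recall Baraglia's crossed homomorphism \cite{Ba}, in the chamber of small perturbations used for $b^+=2$ in \cite{BT}. For $c\in\calS$, let $\Pi_c$ be the space of pairs $(g,\eta)$ of a metric and a self-dual perturbation such that no $(g,\tau\eta)$, $0\leq\tau\leq1$, admits a reducible solution. Since $c\neq0$ and $c^2\geq0$, the class $c$ is never anti-self-dual. So $\Pi_c$ contains every $(g,0)$, and it is contractible.

Fix a homology orientation. If $h,h'\in\Pi_c$ have empty moduli spaces, counting solutions along a generic path between them gives an integer $SW_c(h,h')$. These counts are additive under concatenation. For $f\in\Diff^+(X)$ they satisfy
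\[
SW_{f_*c}(f_*h,f_*h')=\sgn(f_*)\,SW_c(h,h').
\]
Over a compact set of metrics, only finitely many $c\in\calS$ have unperturbed solutions. Fix $g$, and choose $h_c=(g,\eta_c)\in\Pi_c$ with empty moduli space, with $\eta_c=0$ for all but finitely many $c$. Then
\[
\phi(f)=\sum_{c\in\calS}SW_c(h_c,f_*h_{f_*^{-1}c})\,[c]
\]
is a finite sum. It depends only on the isotopy class of $f$, and $\phi(ff')=\phi(f)+\sgn(f_*)f_*\phi(f')$. So it defines a class
\[
\phi\in H^1(\pi_0(\Diff^+(X));\Z[\calS]\otimes\sgn).
\]

Call a function $\lambda:\calS^k\to\Z$ \emph{admissible} if $\lambda(f\bc)=\sgn(f)^k\lambda(\bc)$ for all isometries $f$ and all $\bc=(c_1,\dots,c_k)$. Such a function is a module map $(\Z[\calS]\otimes\sgn)^{\otimes k}\to\Z$. We obtain an untwisted class
\[
\SWbb_\lambda=\lambda_*(\phi\cup\dots\cup\phi)\in H^k(\pi_0(\Diff^+(X));\Z),
\]
which we also pull back to $B\Diff^+(X)$. It has two immediate properties.

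First, if $\lambda_1,\lambda_2,\dots$ have disjoint supports, then each homology class pairs non-trivially with only finitely many $\SWbb_{\lambda_i}$. Indeed, its pairing with $\phi^k$ is represented by a finite sum of tuples.

Second, let $E\to P$ be a bundle whose monodromy is trivial on homology. Then $\phi$ pulls back to $\sum_c\phi_c(E)[c]$, where $\phi_c(E)\in H^1(P;\Z)$ counts solutions over loops, and
\begin{equation}\label{eq:cup}
\SWbb_\lambda(E)=\sum_{\bc\in\calS^k}\lambda(\bc)\,\phi_{c_1}(E)\cup\dots\cup\phi_{c_k}(E).
\end{equation}

\subsection{Surgery on a family of circles}
Suppose that $X$ is obtained from a manifold $M$ with $\pi_1(M)=\Z$ by surgery on a generator. Each $c\in\calS$ then has formal dimension $0$ on $M$. Let $\mathcal M\to S^1$ be a bundle with fiber $M$ and monodromy trivial on homology. Suppose it carries a family of framed circles generating $\pi_1$, and let $\mathcal X\to S^1$ be the fiberwise surgery.

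Choose generic fiberwise data in the space $\Pi_c$ for $M$, which is defined as for $X$. The parameterized moduli space $\frakM$ of $\mathcal M$ is a closed oriented $1$-manifold. The holonomy of the determinant line bundle around the circles defines a map $\hol:\frakM\to U(1)$. Its degree is invariant under homotopies of the data that avoid reducibles.

\begin{pro}[{cf.\ Qiu \cite{Qiu}}]\label{pro:surgery}
We have $\deg(\hol)=\pm2\langle\phi_c(\mathcal X),[S^1]\rangle$, with a sign independent of $c$ and of the family.
\end{pro}

\begin{proof}
We give the argument in order to cover $b^+=2$. Remove neighborhoods of the circles, and attach cylindrical ends modeled on $S^1\times S^2$ with its product metric. Call the resulting fiber $A$.

The class $c$ vanishes on $S^1\times S^2$. By positive scalar curvature, the solutions there are the flat connections. They form a Morse--Bott non-degenerate circle $\mathcal R$, and there are no non-constant trajectories of finite energy. The holonomy of the determinant line bundle is a double covering $\mathcal R\to U(1)$. Let $r_0\in\mathcal R$ be the point that extends over $D^2\times S^2$.

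An unperturbed reducible of finite energy on $A$ would represent $c$ by an anti-self-dual $L^2$ form. This is impossible, because $c\neq0$ and $c^2\geq0$. So take a small generic family of compactly supported perturbations. The parameterized moduli space $\frakM_A$ is then a closed oriented $1$-manifold of irreducibles, and its limit map $\del:\frakM_A\to\mathcal R$ is transverse to $r_0$.

Give the caps $S^1\times D^3$ and $D^2\times S^2$ metrics of positive scalar curvature with cylindrical ends. They have no $L^2$ harmonic $2$-forms. So their moduli spaces consist of flat connections and are unobstructed. The limit maps identify these moduli spaces with $\mathcal R$ and $\{r_0\}$, respectively.

We apply the gluing theorem in the unobstructed case \cite[\S4.5]{Ni}. It says that, for a long neck, the moduli space of the union is the fiber product over $\mathcal R$ of the moduli spaces of the two sides. The parameter in $S^1$ enters only on a compact part of $A$, and adds one dimension to the domain of the linearization. For long necks, the glued data lie in $\Pi_c$, by compactness.

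Thus $\frakM\cong\frakM_A$, and $\hol$ is homotopic to $\del$ followed by the double covering. The moduli space of $\mathcal X$ is $\del^{-1}(r_0)$, so its signed count is $\pm\deg\del$. The orientations are compared by excision. The comparison involves only the homology orientations, since the Dirac operators are complex linear. So the sign is independent of $c$ and of the family.
\end{proof}

\section{Computing the invariant}\label{sec:computing}

\subsection{Gluing along 3-tori}
For a closed manifold $M$, write $\SWcal_M=\sum_cSW(M,c)[c]\in\Z[H_2(M)]$, summing over the classes of formal dimension zero. We identify the intersection lattices of $M_J$, $M_{J,\theta}$ and the fibers of $E_J$. Put $t=[2T']$ and $v=[T]$.

\begin{pro}\label{pro:formula}
In $H^1(P;\Z)\otimes\Z[H_2(M_J)]$ we have
\[
\sum_{c\in\calS}\phi_c(E_J)[c]=\pm\,\SWcal_{M_J}\cdot\sum_{j=1}^m\Big(t\Delta_j'(t)\prod_{l\neq j}\Delta_l(t)\Big)\,d\theta_j .
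\]
\end{pro}

\begin{proof}
Fix $c\in\calS$ and a smooth loop $\ell$ in $P$. We compute $\deg(\hol)$ for the family of manifolds $M_{J,\theta}$ over $\ell$, and apply Proposition~\ref{pro:surgery}.

\emph{Step 1: the perturbation.}
The form $\omega_0=dx\wedge dy+\sqrt2\,dy\wedge dz$ on $\bT$ vanishes on the kernel of $H_2(\bT)\to H_2(M_J)$. So there is a closed form $\omega$ on $M_J$ that equals $\omega_0$ on the slab. Since $\langle\omega,T\rangle\neq0$, we can add a multiple of a Thom form of a copy of $T$ outside the slab to arrange $[\omega]^2>0$. Multiply $\omega$ by a large constant, so that $(2\pi c-[\omega])^2>0$.

Perturb the equations on $M_{J,\theta}$ by the self-dual part of $q^*\omega$. We normalize so that reducibles occur exactly when the self-dual harmonic part of $2\pi c-[\omega]$ vanishes. This never happens.

These data are homotopic, avoiding reducibles, to data in $\Pi_c$. Indeed, such homotopy classes correspond to homotopy classes of nowhere-zero sections of the bundle of self-dual harmonic forms. The sections given by $c$ and by $2\pi c-[\omega]$ are both pulled back from nowhere-zero sections over the Grassmannian of maximal positive subspaces. That Grassmannian is contractible and $b^+\geq2$, so the two sections are homotopic.

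\emph{Step 2: the necks.}
Cut $M_{J,\theta}$ along $m+1$ copies of $\bT$ into $W_1,\dots,W_m$ and the complement $W_0$ of the slab. Choose metrics on the pieces that are products with the standard flat metric near the boundary. The metrics and the forms $q^*\omega$ on the pieces are independent of $\theta$. Only the gluing translations vary.

The cylinder $\R\times\bT$ is K\"ahler, with K\"ahler form proportional to $\omega_0^+$. By the usual argument on K\"ahler surfaces, the curvature of a solution on $\bT$, or of a finite-energy trajectory, has type $(1,1)$. So its Chern class, or relative Chern class, pairs trivially with the constant forms orthogonal to $\omega_0$. As $\omega_0$ has irrational direction, this integral class is zero. We conclude the following; see \cite{Ta01} for the analysis on $\bT$.
\begin{itemize}
\item If $c|_{\bT}\neq0$, there is no solution on $\bT$.
\item If $c|_{\bT}=0$, there is exactly one. It is irreducible and non-degenerate, and consists of the trivial connection and a constant spinor. In particular, it is translation invariant. Every finite-energy trajectory has zero energy, and so is constant.
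\end{itemize}
In the first case, the moduli spaces are empty for long necks, and the coefficient of $[c]$ vanishes on both sides of the formula. From now on assume $c|_\bT=0$.

\emph{Step 3: gluing.}
Attach cylindrical ends to the pieces, and add small generic compactly supported perturbations. A finite-energy solution on $W_j$ has a relative Chern class $\zeta_j\in H^2(W_j,\del W_j)=H_2(W_j)$. Let $n_j(\zeta_j)$ be the signed count of isolated solutions with this class.

We apply the gluing theorem along non-degenerate irreducible critical points \cite{Ta01,Fr}. In the absence of trajectories, it identifies the zero-dimensional moduli space for $c$, once the necks are long, with the finite set of tuples of solutions on the pieces such that $\zeta_0+\dots+\zeta_m=c$. Signs multiply, up to an overall sign.

Apply this first to a single piece with its two ends glued together. From $W_0$ we get $M_J$. So the image of $\sum n_0(\zeta)[\zeta]$ in the group ring of $H_2(M_J)$ is $\pm\SWcal_{M_J}$. From $W_j$, $j\geq1$, we get the knot surgery of $T^4$ using $K_j$. Its invariant is $\pm\Delta_j(t)$ by the knot surgery formula \cite{FS,Ta01}, and $H_2(W_j)$ injects into its homology. Hence
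\begin{equation}\label{eq:pieces}
\sum_\zeta n_j(\zeta)[\zeta]=\pm\Delta_j(t)\qquad(1\leq j\leq m).
\end{equation}

Now apply the theorem to $M_{J,\theta}$. The gluing translations preserve the solution on $\bT$. The glued solution is produced by a contraction mapping, so it depends continuously on $\theta$. Thus each tuple of solutions gives one component of $\frakM$, which maps homeomorphically to the parameter circle of $\ell$, and these are all the components.

\emph{Step 4: the holonomy.}
On such a component, the determinant lines form a line bundle $\mathcal L$ on the total space over $\ell$. It is glued from the line bundles on the pieces by the translations. Up to a universal sign, the degree of $\hol$ on the component is $\langle c_1(\mathcal L),\Gamma\rangle$, where $\Gamma$ is the torus swept out by the circles. This number depends only on $(\zeta_0,\dots,\zeta_m)$. By \eqref{eq:pieces}, we therefore need only consider $\zeta_j=2a_jT'$ for $j\geq1$.

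The class $T'$ is dual to $dx\wedge du$, where $du$ denotes the generator of $H^1(I_j,\del I_j)$, or its image in $H^1(M_J)$. Translation by $\theta_j$ replaces $dx$ with $dx-d\theta_j$. So
\[
c_1(\mathcal L)=q^*\Big(c-2\sum_ja_j\,d\theta_j\wedge du\Big).
\]
The circles move only inside $U_\theta$. Hence $q_*[\Gamma]=[S^1\times\gamma]+w$, where $w$ lies in the second homology of the union of the slab and the three handles. The attaching circles of the handles form a basis of $H_1(\bT)$, so $w\in\Lambda$ and $\langle c,w\rangle=0$. We obtain
\[
\langle c_1(\mathcal L),\Gamma\rangle=\pm2\sum_ja_j\langle d\theta_j,\ell\rangle .
\]
Sum this over all tuples, with their signs. Weighting the coefficient of $t^{a_j}$ in $\Delta_j$ by $a_j$ produces $t\Delta_j'(t)$. Proposition~\ref{pro:surgery} now gives the asserted coefficient of $[c]$.

It remains to check that the right-hand side has no term $[0]$. Every basic class $B$ of $M_J$ satisfies $B\cdot\Theta=0$, by the adjunction inequality. So $B+2aT'=0$ forces $a=0$, and the second factor is antisymmetric under $t\mapsto t^{-1}$, so it has no constant term.
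\end{proof}

The polynomials $t\Delta_j'\prod_{l\neq j}\Delta_l=j(t-t^{-1})\prod_{l\neq j}\Delta_l$ are antisymmetric and have degree $m$. They are linearly independent, because the $j$-th one is the only one that does not vanish at the roots of $\Delta_j$. So they form a basis of the antisymmetric Laurent polynomials of degree at most $m$ over $\Q$.

Define $\xi_a\in H^1(T^m;\Z)$ as the coefficient of $t^a$ in the sum over $j$ in Proposition~\ref{pro:formula}. Then $\xi_{-a}=-\xi_a$, we have $\xi_a=0$ for $|a|>m$, and $\xi_1,\dots,\xi_m$ is a basis of $H^1(T^m;\Q)$. Up to one overall sign, the proposition says that
\begin{equation}\label{eq:final}
\phi_{B+2aT'}(E_J)=SW(M_J,B)\,\xi_a
\end{equation}
for the basic classes $B$ of $M_J$, and that all other $\phi_c(E_J)$ vanish. The expression $B+2aT'$ is unique, since $B\cdot\Theta=0$.

\subsection{Completion of the proof}
Let $Z=E(n)$. Since $V$ is symplectic with trivial canonical class and $b^+(V)=2$, we have $\SWcal_V=\pm1$ \cite{Ta95}. The rim tori of $T$ are null-homologous in $V\setminus T$, because $H^1(V)\to H^1(T)$ is onto. So the fiber sum and knot surgery formulas \cite{FS,Ta01} give
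\begin{equation}\label{eq:SWM}
\SWcal_{M_J}=\pm(v-v^{-1})^n\Delta_J(v^2).
\end{equation}
Let $J_g$ be the $(2,2g+1)$ torus knot, so that $J_0=O$, and put $d_g=n+2g$. The basic classes of $M_{J_g}$ are multiples $pT$ with $|p|\leq d_g$. Up to an overall sign, the invariants of $d_gT$ and $-d_gT$ are $1$ and $(-1)^n$.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
The signature of $X$ is non-zero, so $\Diff(X)=\Diff^+(X)$. By Proposition~\ref{pro:lift}, we can fix $m$ and a class $\beta\in H_k(P;\Z)$ with non-zero image in $H_k(T^m;\Q)$. Some product of $k$ distinct classes among $\xi_1,\dots,\xi_m$ is non-zero on $\beta$. Changing the sign of one index, we find integers $a_1<0<a_2<\dots<a_k$ with $|a_i|\leq m$ and
\[
\kappa=\langle\xi_{a_1}\cdots\xi_{a_k},\beta\rangle\neq0 .
\]
For $g>3m^2$, consider the tuple
\[
\bc_g=(d_gT+2a_1T',\dots,d_gT+2a_kT')\in\calS^k .
\]
Its entries span $\Lambda\otimes\Q$. Define $\lambda_g(f\bc_g)=\sgn(f)^k$ for all isometries $f$, and let $\lambda_g$ vanish off the orbit of $\bc_g$.

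This is clearly well defined for even $k$. If $n=1$, then $b^+(X)=2$, and the isotropic plane $\Lambda\otimes\R$ projects isomorphically onto every maximal positive subspace. Hence
\begin{equation}\label{eq:det}
\sgn(f)=\det(f|_\Lambda)\quad\text{whenever }n=1\text{ and }f\Lambda=\Lambda .
\end{equation}
The stabilizer of $\bc_g$ fixes $\Lambda$ pointwise, so $\lambda_g$ is well defined in this case too. It is admissible by construction.

We claim that if an isometry $f$ satisfies $f\bc_g=(p_iT+2b_iT')_i$ with $|p_i|\leq d_g$ and $|b_i|\leq m$, then $fT=\pm T$ and $fT'=\pm T'$. Indeed, $f$ preserves the primitive lattice $\Lambda$. Write $fT=e_1T+e_2T'$ and $fT'=e_3T+e_4T'$. Then
\[
p_i=e_1d_g+2e_3a_i,\qquad 2b_i=e_2d_g+2e_4a_i .
\]
From $b_1-b_2=e_4(a_1-a_2)$ we get $|e_4|\leq2m$. So $|e_2|d_g\leq6m^2<d_g$, which gives $e_2=0$ and $e_1,e_4=\pm1$. If $e_3\neq0$, then $|p_1|$ or $|p_2|$ exceeds $d_g$, because $a_1<0<a_2$. This proves the claim.

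The claim shows that the functions $\lambda_g$ have disjoint supports. Together with \eqref{eq:cup} and \eqref{eq:final}, it also shows that $\SWbb_{\lambda_g}(E_{J_{g'}})=0$ for $0\leq g'<g$. For $g'=g$, only the four tuples
\[
\bc_g^{\varepsilon,\varepsilon'}=(\varepsilon d_gT+2\varepsilon'a_iT')_i,\qquad \varepsilon,\varepsilon'=\pm1,
\]
contribute. We obtain
\[
\langle\SWbb_{\lambda_g}(E_{J_g}),\beta\rangle=\pm\kappa\sum_{\varepsilon,\varepsilon'}\lambda_g(\bc_g^{\varepsilon,\varepsilon'})\,(\varepsilon^n\varepsilon')^k .
\]
Each term of the sum is $0$ or $1$. This is clear for even $k$, and follows from \eqref{eq:det} for $n=1$. The term with $\varepsilon=\varepsilon'=1$ equals $1$, so the sum is non-zero. The choice of a diffeomorphism from the fiber of $E_{J_g}$ to $X$ affects only the overall sign, since $\lambda_g$ is admissible.

The classes $\SWbb_{\lambda_g}$ therefore define a homomorphism
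\[
H_k(B\Diff(X);\Z)\to\bigoplus_{g>3m^2}\Z
\]
whose matrix on the classes $\alpha_{J_g}$ is triangular with non-zero diagonal. By Lemma~\ref{lem:trivial}, the image of $\ker i_*$ has infinite rank. As a subgroup of $\Z^\infty$, this image is free, so it is isomorphic to $\Z^\infty$ and splits off $\ker i_*$. The same argument applies to $\ker s_*$, using the classes $\mathring\alpha_{J_g}$.
\end{proof}

\section{Addenda}\label{sec:addenda}

\subsection{Degree one}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n=1$. For $k\geq2$, the classes $\SWbb_{\lambda_g}$ above are linearly independent over $\Q$ and are pulled back from $\pi_0(\Diff(X))$. This gives both assertions in these degrees.

For $k=1$ we adapt the argument of \cite{Ba,BT}. Adding up the coefficients of the classes of each divisibility turns $\phi$ into a crossed homomorphism
\[
\Phi:\pi_0(\Diff(X))\to\bigoplus_{d\geq1}\Z,\qquad \Phi(ff')=\Phi(f)+\sgn(f_*)\Phi(f').
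\]
Choose $w\in H_2(M_{J_g})$ with $w\cdot T=1$. It is spherical, since $\pi_1=\Z$. So some loop of circles based at $\gamma$ sweeps out $w$. By general position we may take the circles to be embedded. After traversing the loop twice, we may take them to be framed.

Let $f_g$ be the monodromy of the fiberwise surgery. Proposition~\ref{pro:surgery}, applied with constant data on $M_{J_g}$, gives
\[
\phi(f_g)=\pm\sum_cSW(M_{J_g},c)\,(c\cdot w)\,[c].
\]
By \eqref{eq:SWM}, the component of $\Phi(f_g)$ in position $d$ is $\pm2d_g$ for $d=d_g$, and is zero for $d>d_g$. So the values of $\Phi$ generate a free abelian group $G$ of infinite rank. Reducing modulo $2G$, we get a homomorphism from $\pi_0(\Diff(X))$ onto $G/2G\cong(\Z/2)^\infty$.
\end{proof}

\subsection{Rational homological instability}

\begin{pro}\label{pro:general}
If $Z$ satisfies Assumption~\ref{assum} and $k\geq4$ is even, then the rational homology of $B\Diff_\del(\mathring Z\#S^2\times S^2)$ is infinite-dimensional in degree $k$.
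\end{pro}

\begin{proof}
We use the bundle $E_O$ and let $m$ grow. Since $M_0$ is symplectic, it has a basic class \cite{Ta95}. So $\rho=\sum_BSW(M_0,B)^k$ is positive.

Consider the integer vectors $\ba=(a_1,\dots,a_k)$ with
\[
1\leq-a_1\leq m/4,\qquad m/2<a_2<\dots<a_{k-1}<3m/4,\qquad a_k=m .
\]
Their number grows like a positive multiple of $m^{k-1}$. Let $\lambda_\ba$ be the indicator function of the set of tuples in $\calS^k$ of the form $(c+2a_ie)_i$, where $c,e\in H^2(X;\Z)$ and $e$ is primitive. It is admissible because $k$ is even.

Suppose that such a tuple equals $(B_i+2b_iT')_i$ with basic classes $B_i$ of $M_0$. Modulo $T'$, the class $B_k-B_1$ is then divisible by $2(a_k-a_1)>2m$. There are only finitely many basic classes. So for large $m$ this forces $e=\pm T'$, and then $B_1=\dots=B_k$. By \eqref{eq:cup} and \eqref{eq:final}, the class $\SWbb_{\lambda_\ba}(E_O)$ is the pull-back of
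\[
2\rho\sum_{b\in\Z}\xi_{a_1+b}\cdots\xi_{a_k+b}\in H^k(T^m;\Q).
\]
Only the terms with $b=0$ and $b=-m-a_1$ can be non-zero and involve $\xi_{\pm m}$. The first is $-\xi_{|a_1|}\xi_{a_2}\cdots\xi_{a_k}$. In the second, all indices other than $-m$ have absolute value less than $m/2$. So the monomial $\xi_{|a_1|}\xi_{a_2}\cdots\xi_{a_k}$ occurs in the sum for $\ba$ and in no other. These classes are therefore linearly independent in $H^k(T^m;\Q)$.

By Proposition~\ref{pro:lift}, the kernel of the pull-back to $P$ has dimension $O(m^{k-2})$. Hence the dimension of the span of the classes $\SWbb_{\lambda_\ba}(E_O)$ tends to infinity with $m$. The fiber $X=Z\#S^2\times S^2$ does not depend on $m$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instability}]
As in \cite{KL}, it remains to solve a geography problem. We use two facts.
\begin{itemize}
\item There is a simply-connected spin symplectic manifold $Z_+$ of positive signature $16b$ that contains a symplectic torus of square zero with simply-connected complement \cite{Pa}.
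\item Suppose that a fiber sum $Z_1\#_TZ_2$ along tori with simply-connected complements is spin. Then $(Z_1\#_TZ_2)\#S^2\times S^2\cong Z_1\#Z_2\#2S^2\times S^2$, by Mandelbaum's lemma \cite[Lemma~4]{Go91}.
\end{itemize}

Write $\sigma(X)=-16r_0-e$, with $e=0$ if $X$ is spin and $1\leq e\leq16$ otherwise. For large $l$, put $r=lb+r_0$. Form the symplectic fiber sum of $E(2r)$ with $l$ copies of $Z_+$ along nearby regular fibers, choosing spin gluings \cite{Go95}. Blow up $e$ points near these fibers, and call the result $Z_l$. It satisfies Assumption~\ref{assum} for large $l$, since $2\chi+3\sigma=l\,c_1^2(Z_+)-e$ and $c_1^2(Z_+)>0$.

Repeated use of Mandelbaum's lemma gives
\[
Z_l\#S^2\times S^2\cong lZ_+\#\,rK3\,\#\,e\overline{\CP}^2\#(l+r)S^2\times S^2 .
\]
By Wall's theorem \cite{Wa}, $Z_+\#bK3$ is stably diffeomorphic to $S^4$. Likewise, for a fixed large $l_0$, the manifold $l_0Z_+\#(l_0b+r_0)K3\#e\overline{\CP}^2$ is stably diffeomorphic to $X$. Once $l$ is large, there are enough summands $S^2\times S^2$ to absorb the remaining $l-l_0$ copies of $Z_+\#bK3$ one at a time, and then to make the second identification. So $Z_l\#S^2\times S^2\cong X\#N_lS^2\times S^2$ with $N_l\to\infty$. Proposition~\ref{pro:general} gives the first assertion.

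Galatius and Randal-Williams \cite{GRW} compute the direct limit of these homology groups over $N$, also in dimension $4$. Rationally it is finite-dimensional in each degree. So the stabilization maps cannot be injective for all large $N$.
\end{proof}

\subsection{Questions}\label{sec:questions}
Our method gives no rational class in degree one. For $X=E(n)\#S^2\times S^2$, each $c\in\calS$ is fixed by an isometry with $\sgn=-1$, so every admissible function on $\calS$ vanishes. The following remains open.

\begin{ques}
Is there a simply-connected closed $4$-manifold $X$ with $\dim H_1(B\Diff(X);\Q)=\infty$?
\end{ques}

In odd degrees we used $b^+=2$, through \eqref{eq:det}.

\begin{ques}
For $n\geq2$ and odd $k\geq3$, is $H_k(B\Diff(E(n)\#S^2\times S^2);\Q)$ infinite-dimensional?
\end{ques}

\end{document}
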